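\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\bar A}
\newcommand{\bD}{\bar D}
\newcommand{\bX}{\bar X}
\newcommand{\sK}{\mathsf K}
\newcommand{\saw}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Criterion}[Theorem]{Criterion}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[$\Q$-homology projective planes with trivial canonical class]{$\Q$-homology projective planes with quotient singularities and numerically trivial canonical class}
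\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the singularities of all complex $\Q$-homology projective planes with quotient singularities and numerically trivial canonical class. Besides the 31 known Gorenstein types there are exactly 176. The non-Gorenstein surfaces are rigid, finite in number and defined over number fields. We construct them by gluing lattices and from extremal rational elliptic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A normal projective surface $S$ with the Betti numbers of $\PP^2$ is called a $\Q$-homology projective plane. We assume throughout that $S$ has quotient singularities. Koll\'ar asked for a classification of these surfaces in \cite{Kollar}. Since the Picard number is one, the problem has three parts, according to the sign of $K_S$.

For negative $K_S$ one obtains log del Pezzo surfaces of rank one, which were classified by Keel--McKernan \cite{KM} and Lacini \cite{Lacini}. For positive $K_S$ no classification is known. If $K_S\equiv0$ and $S$ is Gorenstein, the minimal resolution is an Enriques surface. Hwang, Keum and Ohashi \cite{HKO} narrowed this case down to 31 singularity types, and Sch\"utt \cite{S} proved that each of them occurs, always with one modulus.

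This paper treats the rest of the case $K_S\equiv0$, that is, the rational log Enriques surfaces of Picard number one. Their basic invariant is the index, the least $I>0$ with $IK_S\sim0$.

\begin{Theorem}\label{thm}
For non-Gorenstein $\Q$-homology projective planes $S$ with $K_S\equiv0$, the following hold.
\begin{enumerate}[(i)]
\item There is exactly one non-Gorenstein point if $I=2$, and there are exactly two if $I>2$.
\item Exactly $176$ singularity types occur. They are listed in Tables \ref{T:types} and \ref{T:two}, and are distributed as follows:
\[
\begin{array}{c|cccccccccccccc}
I&2&3&4&5&6&7&8&9&10&11&13&14&17&19\\ \hline
\text{types}&55&17&16&24&7&22&5&6&4&9&5&1&3&2
\end{array}
\]
\item Each $S$ is equisingularly rigid: $H^1(S,T_S)=0$. There are finitely many such surfaces, and each is defined over a number field.
\end{enumerate}
\end{Theorem}

Together with \cite{HKO,S}, this settles the case $K_S\equiv0$ of Koll\'ar's problem on the level of singularity types: there are $207$. We do not count the isomorphism classes within a type.

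The study of log Enriques surfaces goes back to Zhang \cite{Zhang} and Blache \cite{Blache}, and their largest index is known to be 19 \cite{ETW}. Closest to Theorem \ref{thm} is the classification of extremal log Enriques surfaces by Oguiso and Zhang \cite{OZ}. Their seven surfaces realize our types of index 2 and 3 without rational double points. Further types without rational double points appear in \cite{Zhang,OZ5,Wang}. Kudryavtsev \cite{Ku} classified log Enriques surfaces having a divisor of small log discrepancy.

The proof rests on a Riemann--Roch identity which involves only the ends of the resolution graphs (Proposition \ref{prop:RR}). It shows that the index determines these ends up to cancellation, and this leaves few enough candidates to be treated by hand.

Sections \ref{s:ends} and \ref{s:cover} establish the identity, part (i) and rigidity. Section \ref{s:series} lists the candidates for $I>2$, and Section \ref{s:obs} discards those which do not occur. The others are constructed in Sections \ref{s:glue} and \ref{s:pairs}. Index two is the subject of Section \ref{s:two}, where we build on the families of \cite{S}.

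\subsubsection*{Conventions}
The ground field is $\C$. Root lattices are negative definite, `$+$' denotes their orthogonal sum, and $A_0=0$. Determinants and norms are taken in absolute value. We write $[b_1,\dots,b_l]$ for a chain of smooth rational curves of squares $-b_i$.

\section{Ends of quotient singularities}\label{s:ends}

Consider a quotient singularity of index $e>1$. On its minimal resolution, the canonical divisor pulls back to $K+\sum a_iD_i$ with $a_i\in\frac1e\Z$ and $0<a_i<1$. The dual graph is a chain or a fork with three arms. We label the singularity by the Dynkin type of its index one cover, where $A_0$ stands for a smooth point.

\begin{Definition}
The \emph{ends} of a chain are the coefficients of its first and its last curve (which may be the same curve). The ends of a fork are the coefficients of its three tips together with $1-a_0$, where $a_0$ is the coefficient of the central curve.
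\end{Definition}

\subsection{Chains}
The singularity $\frac1N(1,q)$ has ends $1-\frac{q+1}N$ and $1-\frac{q'+1}N$, where $qq'\equiv1$ mod $N$. In lowest terms these are $k/e$ and $k'/e$. With $n=N/e$, the singularity is thus
\begin{equation}\label{eq:chain}
\frac1{ne}\bigl(1,\,n(e-k)-1\bigr),\qquad n\equiv-k^{-1}-k'^{-1}\mod e.
\end{equation}
Its label is $A_{n-1}$, and its graph has determinant $ne$.

\subsection{Forks}\label{ss:forks}
We use Brieskorn's classification \cite{Brieskorn}, see also \cite[Table 1]{HK}. The arms have determinants $(2,2,t)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, and $a_0=1-1/m$ for an integer $m$. These data determine the singularity. The graph has determinant $4m$, $3m$, $2m$ or $m$, respectively. On an arm of determinant $s$, let $a$ be the coefficient of the tip and $a'$ that of the curve next to the centre. Adjunction gives
\begin{equation}\label{eq:arm}
sa-a_0\in\Z_{\geq0},\qquad sa'\in\Z+\Z a_0.
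\end{equation}
There are three cases. Inverses are taken modulo $m$ and ends modulo $1$.
\begin{itemize}
\item For arms $(2,2,t)$ and even $m$ we have $e=2m$. The cover is $A_{2t-1}$, and the covering group reverses the diagram. We write $\bA_{2t-1}$. The ends are $\frac1m,\frac{m-1}{2m},\frac{m-1}{2m},\frac{-t^{-1}}m$.
\item For arms $(2,3,3)$ and $m\equiv3$ mod $6$ we have $e=3m$. The cover is $D_4$, and the group rotates the diagram. We write $\bD_4$. For $e=9$ the ends are $\frac29,\frac39,\frac39,\frac59$.
\item Otherwise $e=m$ is prime to the determinants $s$ of the arms. The label is $D_{t+2}$, $E_6$, $E_7$ or $E_8$. The ends are $\frac1m$ and the three numbers $\frac{-s^{-1}}m$.
\end{itemize}
For labels without a bar, the covering group acts trivially on the Dynkin diagram.

\begin{Lemma}\label{lem:ends}
The sum of $a-\frac12$ over the ends $a$ of one singularity exceeds $-1$.
\end{Lemma}

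\begin{proof}
This is clear for a chain. For a fork, \eqref{eq:arm} shows that the coefficients of the tips add up to at least $a_0\sum1/s>a_0$.
\end{proof}

\section{The canonical cover}\label{s:cover}

From now on $S$ is as in Theorem \ref{thm}. Let $\pi:V\to S$ be the minimal resolution and write $\pi^*K_S=K_V+\Delta$ with $\Delta=\sum a_iD_i\neq0$. Then $V$ is rational.

The canonical cover $\bX\to S$ is Galois with cyclic group $G=\langle g\rangle$ of order $I$, which acts faithfully on the 2-form. Above a point of index $e$ the stabilizer has order $e$. The surface $\bX$ is abelian or a K3 surface with rational double points \cite{Zhang}. In the abelian case, diagonalizing $g$ gives two invariant forms $dz_j\wedge d\bar z_j$, contradicting $b_2(S)=1$. Hence the minimal resolution $X$ of $\bX$ is a K3 surface.

Put $\saw x=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw x=0$ for $x\in\Z$.

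\begin{Proposition}\label{prop:RR}
Let $I>2$. Summing over the ends of all non-Gorenstein points, we have
\[
\sum_a\saw{\nu a}=
\begin{cases}
\mp1&\text{if }\nu\equiv\pm1\mod I,\\
0&\text{for all other integers }\nu.
\end{cases}
\]
\end{Proposition}

\begin{proof}
Let $L_\nu=\lfloor\nu\pi^*K_S\rfloor$. The normalization of $V$ in $\C(X)$ has rational singularities, and its structure sheaf pushes forward to $\bigoplus_{\nu\bmod I}\mathcal O(L_\nu)$. Since $L_0=0$ and $L_1=K_V$ account for all of $H^*(\mathcal O_X)$, we find $\chi(L_\nu)=1$ for $\nu\equiv0,1$ and $\chi(L_\nu)=0$ otherwise.

Let $F$ be the fractional part of $\nu\Delta$ and $E$ its reduced support. Then $L_\nu\equiv-F$ and $L_{-\nu}\equiv F-E$, so Riemann--Roch gives
\[
\chi(L_{-\nu})-\chi(L_\nu)=-\bigl(F-\tfrac12E\bigr).(K_V+E)=\sum_i\saw{\nu a_i}(2-v_i).
\]
Here $v_i$ counts the neighbours of $D_i$ in $E$. If we count all neighbours instead, the right-hand side becomes the sum over the ends.

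It remains to show that this makes no difference. Let $D_j\not\subset E$, so that $\nu a_j\in\Z$. We claim that $\saw{\nu a_i}$ sums to zero over the neighbours of $D_j$. By adjunction, these $\nu a_i$ have integral sum. This proves the claim if at most two of them are non-integral. At the centre of a fork, their denominators divide the determinants of the arms by \eqref{eq:arm}. For each of the four kinds of triples, an integral sum then forces one summand to be an integer.
\end{proof}

Let $R$ be the root lattice of the rational double points of $S$, and $r=\rk R$. Denote the indices of the other singular points by $e_i$ and their labels by $\Sigma_i$.

\begin{Proposition}\label{prop:two}
Part (i) of Theorem \ref{thm} holds, and $H^1(S,T_S)=H^2(S,T_S)=0$. If $I>2$, then
\begin{equation}\label{eq:euler}
\frac I{e_1}(\rk\Sigma_1+1)+\frac I{e_2}(\rk\Sigma_2+1)+Ir=24-I.
\end{equation}
\end{Proposition}

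\begin{proof}
Let $\chi\neq1$ be a character of $G$. As $\bX$ has no odd rational cohomology, additivity of the equivariant Euler characteristic gives
\begin{equation}\label{eq:eigen}
\dim H^2(\bX,\C)_\chi=3-\#\{x\in S:\ \chi\text{ is non-trivial on the stabilizer above }x\}.
\end{equation}
Let $\chi$ be the character of the 2-form and $k$ the number of non-Gorenstein points. The eigenspace has dimension $3-k$ and contains $H^{2,0}$. For $I=2$ it also contains $H^{0,2}$, so $k=1$. For $I>2$ we get $k\leq2$, and $k=1$ is excluded by Lemma \ref{lem:ends} and Proposition \ref{prop:RR} with $\nu=1$.

In both cases the eigenspace has no $(1,1)$-part. Contraction with the 2-form identifies $H^j(S,T_S)=H^j(\bX,T_{\bX})^G$ with the part $H^{1,j}(\bX)_\chi$ of the orbifold Hodge decomposition. This vanishes for $j=1,2$. Finally, \eqref{eq:euler} expresses that $X$ has Euler number $24$.
\end{proof}

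\section{Candidates of index greater than two}\label{s:series}

Let $I>2$. Represent the end $k/I$ by a symbol $[k]$, subject to $[I-k]=-[k]$ and $[I/2]=0$. Let $N_I$ be the sum of the symbols of all ends of $S$.

\begin{Lemma}\label{lem:N}
The index is one of the following, and $N_I$ is the sum of the given symbols:
\[
\begin{array}{c|cccccc}
I&3&4&5&6&7&8\\ \hline
&1,1,1,1,1,1&1,1,1,1&1,1,1,2&1,1,2,2&1,1,2,3&1,2,2,3
\end{array}
\]
\[
\begin{array}{c|ccccccc}
I&9&10&11&13&14&17&19\\ \hline
&1,2,3,3&1,2,3,4&1,2,3,5&1,3,4,5&2,3,4,5&2,3,5,7&3,4,5,7
\end{array}
\]
\end{Lemma}

\begin{proof}
By \eqref{eq:euler} we have $I\leq22$. Equality would require two points $A_0$ of index 22, but $n$ is even in \eqref{eq:chain} when $e$ is.

The functions $\nu\mapsto\saw{\nu k/I}$ with $0<k<I/2$ are linearly independent over $\Q$. Indeed, let $e$ be the largest reduced denominator in a relation. The Fourier coefficient at $\exp(2\pi i\nu/e)$ gives a non-trivial relation among the numbers $\cot(\pi v/e)$ with $0<v<e/2$ prime to $e$. No such relation exists \cite{Okada}.

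Hence the equations of Proposition \ref{prop:RR} have at most one rational solution. Substitution shows that the above sums solve them. For the remaining indices, the solution has the following coefficients at $[1],[2],\dots$, and it is not integral:
\[
\begin{array}{ll@{\qquad}ll}
12:&\frac12(1,2,2,2,1)&18:&\frac13(1,1,2,2,2,2,1,1)\\[2pt]
15:&\frac12(1,1,2,1,2,0,1)&20:&\frac12(0,1,1,1,2,1,1,1,0)\\[2pt]
16:&\frac12(1,1,1,2,1,1,1)&21:&\frac14(1,1,2,1,3,2,4,1,2,-1).
\end{array}\qedhere
\]
\end{proof}

We now split $N_I$ into the contributions of two singularities from Section \ref{s:ends} and impose \eqref{eq:chain} and \eqref{eq:euler}. A chain contributes two symbols, both with reduced denominator $e$. For a fork one subtracts its contribution from $N_I$ and inspects the remainder.

\begin{Example}[$I=7$]
Here $N_7=2[1]+[2]+[3]$, which splits between two chains in two ways. The forks $E_6,E_7,E_8$ contribute $[1]+2[2]+[3]$, $[1]+[3]$ and $[1]+[2]$. The fork $D_{t+2}$ contributes $[1]+2[3]+[\kappa]$ with $\kappa=-t^{-1}$. The remainder $[1]+[2]-[3]-[\kappa]$ belongs to a singularity only for $\kappa=1,2,4$. Altogether we obtain five splittings.
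\end{Example}

The outcome is Table \ref{T:series}. Its second column gives the symbols of the two points after cancellation. Their greatest common divisor with $I$ is $I/e_i$, so a row and a label determine the singularity. Equation \eqref{eq:euler} becomes
\[
t+s+r=c,
\]
where a label such as $E_7$ takes the parameter of the $A$-label of the same rank. The labels $D_\mu$ and $\bA_\mu$ require $\mu\geq4$. By \cite[Theorem 1.1]{HK}, the surface $S$ has at most four singular points, so $R$ has at most two summands. We call the resulting triples $(\Sigma_1,\Sigma_2;R)$ the \emph{candidates}, omitting $R$ if it is zero. For $I=4$ the two labels are unordered.

\begin{table}[ht!]
\small
\[
\begin{array}{|lcllc|}
\hline
I&\text{ends}&\Sigma_1&\Sigma_2&c\\ \hline
3&1,1,1,1\mid1,1&D_{4+3t}&A_{3s},D_{3s}&5\\
4&1,1\mid1,1&A_{1+4t},\bA_{1+4t}&A_{1+4s},\bA_{1+4s}&4\\
5a&1,1\mid1,2&A_{2+5t},E_7&A_{5s},D_{5s}&3\\
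5b&1,1,2,2\mid1,3&D_{6+5t}&A_{1+5s},E_6&2\\
6&1,1\mid2,2&A_{3+6t}&A_{3s},D_6&2\\
7a&1,1\mid2,3&A_{4+7t}&A_{4+7s}&1\\
7b&1,2\mid1,3&A_{1+7t},E_8&A_{7s},D_{7s},E_7&2\\
7c&1,1,3,3\mid2,4&D_{8+7t}&A_{7s}&1\\
7d&1,2,3,3\mid1,4&D_{5+7t}&A_{3+7s}&1\\
7e&1,2,2,3\mid1,5&E_6\ (t=0)&A_{2+7s}&1\\
8a&1,3\mid2,2&A_{3+8t}&A_{1+4s},\bA_5&1\\
8b&2,2,3,3\mid1,5&\bA_{5+8t}&A_{1+8s}&1\\
9a&1,2\mid3,3&A_{2+9t}&A_{3s}&1\\
9b&2,3,3,5\mid1,4&\bD_4\ (t=0)&A_{9s},D_9&1\\
10&1,3\mid2,4&A_{1+10t}&A_{5s},D_5&1\\
11a&1,5\mid2,3&A_{11t},D_{11}&A_{11s}&1\\
11b&1,2\mid3,5&A_3&A_8&0\\
11c&1,3\mid2,5&A_5&A_6&0\\
11d&1,2,5,5\mid3,6&D_7&A_4&0\\
11e&1,3,5,5\mid2,6&D_9&A_2&0\\
11f&1,2,5,7\mid3,4&E_8&A_3&0\\
13a&1,3\mid4,5&A_2&A_7&0\\
13b&1,4\mid3,5&A_1&A_8&0\\
13c&1,5\mid3,4&A_3&A_6&0\\
13d&1,3,4,6\mid5,7&E_7&A_2&0\\
13e&1,4,5,6\mid3,7&E_8&A_1&0\\
14&3,5\mid2,4&A_5&A_1&0\\
17a&2,3\mid5,7&A_1&A_4&0\\
17b&2,5\mid3,7&A_0&A_5&0\\
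17c&2,7\mid3,5&A_2&A_3&0\\
19a&3,4\mid5,7&A_0&A_3&0\\
19b&3,5\mid4,7&A_1&A_2&0\\ \hline
\end{array}
\]
\caption{Series of candidates}\label{T:series}
\end{table}

The next three sections prove the following.

\begin{Theorem}\label{thm:big}
A candidate occurs if and only if it is listed in Table \ref{T:types}.
\end{Theorem}

\begin{table}[ht!]
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|p{13.6cm}|}
\hline
3& $(D_{19},A_0)_4$, $(D_{16},A_3)_4$, $(D_{13},A_6)_{28}$, $(D_7,A_{12})_{52}$, $(D_4,A_{15})_4$, $(D_7,D_{12})_4$, $(D_{16},A_0;A_1)_2$, $(D_{10},A_6;A_1)_{14}$, $(D_7,A_9;A_1)_{20}$, $(D_{10},D_6;A_1)_2$, $(D_{10},A_0;A_3)_4$, $(D_7,A_3;A_3)_4$, $(D_4,A_6;A_3)_{28}$, $(D_{10},A_0;A_2+A_1)$, $(D_7,A_0;A_4)_{20}$, $(D_4,A_0;D_5)_4$, $(D_4,A_0;D_4+A_1)_2$\\ \hline
4& $(A_{17},A_1)$, $(A_{13},A_5)$, $(A_9,A_9)$, $(\bA_{17},A_1)$, $(\bA_{13},A_5)$, $(\bA_9,\bA_9)$, $(\bA_{13},A_1;A_1)$, $(\bA_5,A_9;A_1)$, $(A_9,A_1;A_2)$, $(A_5,A_5;A_2)$, $(\bA_5,A_5;A_2)$, $(A_5,A_1;A_3)$, $(\bA_5,A_1;A_2+A_1)$, $(A_1,A_1;A_4)$, $(A_1,A_1;D_4)$, $(A_1,A_1;A_3+A_1)$\\ \hline
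5a& $(A_{17},A_0)_{18}$, $(A_{12},A_5)_{78}$, $(A_7,A_{10})_{88}$, $(A_2,A_{15})_{48}$, $(A_2,D_{15})_{12}$, $(E_7,A_{10})_{22}$, $(E_7,D_{10})_2$, $(A_{12},A_0;A_1)_{26}$, $(A_7,A_5;A_1)_{24}$, $(A_2,A_{10};A_1)_{66}$, $(E_7,A_5;A_1)_6$, $(E_7,D_5;A_1)_4$, $(A_7,A_0;A_2)_{24}$, $(E_7,A_0;A_2)_6$, $(A_2,A_5;A_2)_6$, $(A_2,D_5;A_2)_4$, $(A_2,A_0;A_3)_{12}$, $(A_2,A_0;A_2+A_1)_2$\\
5b& $(D_{16},A_1)_2$, $(D_{11},A_6)_{28}$, $(D_6,A_{11})_{12}$, $(D_{11},A_1;A_1)_4$, $(D_6,A_6;A_1)_{14}$, $(D_6,E_6;A_1)_6$\\ \hline
6& $(A_{15},A_0)$, $(A_3,A_6)$, $(A_3,D_6)$, $(A_9,A_0;A_1)$, $(A_3,A_3;A_1)$, $(A_3,A_0;A_2)$, $(A_3,A_0;2A_1)$\\ \hline
7a& $(A_{11},A_4)$, $(A_4,A_{11})$\\
7b& $(A_{15},A_0)_{16}$, $(A_8,A_7)_{72}$, $(A_8,E_7)_{18}$, $(E_8,A_7)_8$, $(E_8,D_7)_4$, $(E_8,E_7)_2$, $(A_1,A_{14})_{30}$, $(A_1,D_{14})_2$, $(A_8,A_0;A_1)_{18}$, $(E_8,A_0;A_1)_2$, $(A_1,A_7;A_1)_8$, $(A_1,D_7;A_1)_4$, $(A_1,E_7;A_1)_2$, $(A_1,A_0;A_2)_6$, $(A_1,A_0;2A_1)_2$\\
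7c--e& $(D_{15},A_0)_4$, $(D_8,A_7)_8$; $(D_{12},A_3)_4$, $(D_5,A_{10})_{44}$; $(E_6,A_9)_{30}$\\ \hline
8a,b& $(A_{11},A_1)$, $(A_3,A_5)$, $(A_3,\bA_5)$; $(\bA_{13},A_1)$, $(\bA_5,A_9)$\\ \hline
9a,b& $(A_{11},A_0)$, $(A_2,A_3)$, $(A_2,A_0;A_1)$; $(\bD_4,A_9)$, $(\bD_4,D_9)$, $(\bD_4,A_0;A_1)$\\ \hline
10& $(A_{11},A_0)$, $(A_1,A_5)$, $(A_1,D_5)$, $(A_1,A_0;A_1)$\\ \hline
11a& $(A_{11},A_0)$, $(A_0,A_{11})$, $(D_{11},A_0)_4$, $(A_0,A_0;A_1)_2$\\
11b--f& $(A_3,A_8)_{36}$; $(A_5,A_6)_{42}$; $(D_7,A_4)_{20}$; $(D_9,A_2)_{12}$; $(E_8,A_3)_4$\\ \hline
13a--e& $(A_2,A_7)_{24}$; $(A_1,A_8)_{18}$; $(A_3,A_6)_{28}$; $(E_7,A_2)_6$; $(E_8,A_1)_2$\\ \hline
14& $(A_5,A_1)$\\ \hline
17a--c& $(A_1,A_4)_{10}$; $(A_0,A_5)_6$; $(A_2,A_3)_{12}$\\ \hline
19a,b& $(A_0,A_3)_4$; $(A_1,A_2)_6$\\ \hline
\end{tabular}
\medskip
\caption{The 121 types of index $I>2$ (subscripts refer to Criterion \ref{crit})}\label{T:types}
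\end{table}

\section{Lattice obstructions}\label{s:obs}

In this section we keep the given surface $S$; the generalities also apply to $I=2$. Let $\Sigma\subset\Lambda=H^2(X,\Z)$ be spanned by the curves contracted in $\bX$. Let $\Sigma'$ be its primitive closure, and put $C=\Sigma'/\Sigma$ and $M=\Sigma^\perp$. The lattice $M^G$ is generated by a nef and big class $h$. By Riemann--Roch, every root of $\Sigma'$ lies in $\Sigma$. The discriminant forms of $\Sigma'$ and $M$ are $G$-equivariantly anti-isometric \cite{Nikulin}.

Let $d$ be the product of the determinants of all resolution graphs of $S$. Since $\Pic(V)$ is unimodular,
\begin{equation}\label{eq:h}
h^2\in Id\cdot(\Q^\times)^2.
\end{equation}

We recall the minimal norms of the non-zero classes in the discriminant groups:
\begin{equation}\label{eq:norms}
A_{n-1}:\ \frac{j(n-j)}n,\qquad D_\mu:\ 1,\ \frac\mu4,\ \frac\mu4,\qquad E_6:\ \frac43,\ \frac43,\qquad E_7:\ \frac32.
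\end{equation}

\subsection{Binary codes}\label{ss:code}
An element of order two in $C$ is represented by half the sum of 8 or 16 disjoint curves \cite{NikulinK}. We call it a \emph{word}. The curves which can take part in a word are called \emph{admissible}. There are $n$ of them in $A_{2n-1}$, two in $D_{2n+1}$ and three in $E_7$; in these cases a word contains all or none of them. There are $n+1$ in $D_{2n}$.

If the 2-part of $\Sigma^\vee/\Sigma$ has length $\lambda$, the words span a code of dimension
\[
k\geq(\lambda-\rk M)/2.
\]
Suppose that fewer than 16 curves are admissible. Then all words have weight 8, so the code is a repeated simplex code. That is, its support consists of $2^k-1$ blocks of $2^{4-k}$ curves, and two curves share a block exactly if they lie in the same words.

\subsection{Eigenspaces}
For a prime $\ell\nmid I$, the $\ell$-parts of $C$ and of the discriminant groups split according to the characters of $G$. If $\chi$ occurs once in $M\otimes\C$, the corresponding part of $M^\vee/M$ is a cyclic module. The same then holds for $\Sigma'$. We refer to this as \emph{cyclicity}. It applies to the trivial character, and by \eqref{eq:eigen} to all characters if $I$ is $4$ or an odd prime.

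Suppose moreover that $\ell$ is odd and $\chi=\pm1$, and let $h_\chi$ generate the eigenlattice in $M$. Assume that the $\chi$-part of $\Sigma^\vee/\Sigma$ at $\ell$ is non-zero, comes from a single orbit of $j$ chains $A_{n-1}$, and meets $C$ trivially. Up to the square of a unit, a generator has square $j/n$ modulo $\Z_\ell$. Comparing with the discriminant form of $M$, we obtain
\begin{equation}\label{eq:sq}
-jnh_\chi^2\in(\Q_\ell^\times)^2.
\end{equation}
The same holds for $E_6$ and $\ell=3$, with $n=-3$. For $I=4$, the faithful part of $M$ is a binary lattice with a rotation of order four, so its determinant is a square. Hence $h_{-1}^2$ equals $-d\det\Sigma$ up to squares.

\subsection{Odd primes}
The following candidates violate \eqref{eq:sq}. We give $-jnh_\chi^2$ modulo rational squares. The hypothesis on $C$ holds because $\ell^2\nmid n$, except for $A_8$, where the only possible overlattice is the root lattice $E_8$.
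\[
\begin{array}{clcc|clcc}
I&\chi=1&\ell&&I&\chi=1&\ell&\\ \hline
3&(D_7,A_6;A_2)&7&-1&5&(A_{12},D_5)&13&-5\\
4&(\bA_9,A_9)&5&-2&5&(D_{11},E_6)&3&5\\
4&(\bA_5,A_{13})&7&-2&6&(A_9,A_3)&5&-3\\
4&(A_{13},A_1;A_1)&7&-1&7&(A_8,D_7)&3&-7\\
4&(A_9,A_5;A_1)&5&-3&4&(\bA_9,A_1;A_2)&3&-1\\
4&(\bA_9,A_5;A_1)&3&-1&4&(\bA_5,\bA_5;A_2)&3&-1\\ \hline
I&\chi=-1&\ell&&I&\chi=-1&\ell&\\ \hline
4&(\bA_{13},\bA_5)&3&14&4&(\bA_5,A_1;A_3)&3&2\\
4&(\bA_9,\bA_5;A_1)&3&5&4&(A_5,A_1;A_2+A_1)&3&2
\end{array}
\]
Three more candidates fail cyclicity for $\chi=1$. For $(A_1,A_1;2A_2)$ with $I=4$, the 3-part is anisotropic of length two. For $(A_4,A_4;A_1)$ and $(E_6,A_2;A_1)$ with $I=7$, the 5-part, resp.\ 3-part, has length two, and all its non-zero isotropic classes contain roots.

\subsection{The prime $2$ for odd prime index}
Here the invariant part of the discriminant form of $\Sigma$ is that of $\Sigma_1+\Sigma_2+R$, with the norms on $R$ multiplied by $I$. For the following candidates its 2-part has length three. By \eqref{eq:norms} it has no class of order two and minimal norm 4 or 8, so cyclicity fails.
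\begin{itemize}
\item $I=3$, $R=0$: $(D_{10},A_9)$, $(D_{13},D_6)$, $(D_{10},D_9)$, $(D_4,D_{15})$.
\item $I=3$, $R=A_1$: $(D_{13},A_3)$, $(D_4,A_{12})$, $(D_7,D_9)$.
\item $I=3$, $R=A_2$: $(D_{10},A_3)$, $(D_4,A_9)$, $(D_7,D_6)$, $(D_4,D_9)$.
\item $I=3$: $(D_7,A_3)$ and $(D_4,A_6)$ with $R=A_2+A_1$; $(D_4,A_3)$ with $R=A_4$ or $2A_2$; $(D_4,A_0)$ with $R=A_5$ or $A_4+A_1$.
\item $I=5$: $(A_7,D_{10})$, $(A_7,D_5;A_1)$, $(A_2,D_{10};A_1)$, $(D_6,A_1;A_2)$.
\item $I=7$: $(D_8,A_0;A_1)$, $(D_5,A_3;A_1)$.
\end{itemize}
For $I=3$ and $(D_4,D_{12};A_1)$, $(D_4,D_6;A_3)$, $(D_4,D_6;A_2+A_1)$ the length is five. This calls for two independent invariant words, but no two possible words add up to a word.

If the 2-part of $R^\vee/R$ is not cyclic, cyclicity for $\chi\neq1$ requires a code of dimension at least the order of $2$ modulo $I$. This code is supported on the $I$ copies of $R$ and is killed by $1+g+\dots+g^{I-1}$. For $I=3$ and $R=2A_1$, $D_4$ or $A_3+A_1$, such classes have minimal norm at most $3$. For $I=5$ and $R=2A_1$, we would need dimension four on ten curves. All candidates with these $I$ and $R$ are therefore excluded.

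\subsection{The prime $2$ for $I=4,8$}
Let $I=4$ and $R=2A_1$. Then $\lambda=10$ and $\rk M=4$, so $k\geq3$. There are 14 admissible curves, and they must form blocks of size two. But one of the $\Sigma_i$ contains at least three of them, a contradiction.

Let $I=8$ and $R=A_1$. In both series $\lambda=\rk M+2$, so the code is non-zero. As $G$ is a 2-group, there is an invariant word. Only four admissible curves lie above the non-Gorenstein points, so this word consists of the eight curves above $R$. Since $G$ is cyclic, it descends to a torsion class of Weil divisors on $S$. This class is non-trivial at the node and is a local multiple of $K_S$ at the other two singular points.

Write $\Delta=\Delta_1+\Delta_2$ according to these two points, and let $a$ be the $(-2)$-curve above the node. Since $\Delta\equiv-K_V$, we obtain a class $\frac12a+z\Delta_1\in\Pic(V)$ with $z\in\Z$. Its product with $\Delta$ gives $z\Delta_1^2\in\Z$. Then its square $-\frac12+z^2\Delta_1^2$ is not an integer, a contradiction.

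\subsection{Summary}
For $I=3,4,5,6,7,8$ there are $51,33,35,8,27,7$ candidates. We have excluded $34,17,11,1,5,2$ of them. Table \ref{T:types} consists of the others together with all candidates of larger index. This proves the `only if' part of Theorem \ref{thm:big}.

\section{Gluing technique}\label{s:glue}

We now construct $\Lambda$ with its $G$-action from a candidate. The approach of gluing a twisted cyclotomic lattice to a root lattice is borrowed from McMullen \cite{McMullen}. Let $I=p$ be an odd prime and $\zeta$ a primitive $p$th root of unity. Let $G$ act on $\Sigma=\Sigma_1+\Sigma_2+pR$ by permuting the copies of $R$.

\begin{Criterion}\label{crit}
Assume that $p\nmid\det\Sigma$. Let $\Sigma'\supset\Sigma$ be an even $G$-invariant overlattice without new roots such that
\begin{enumerate}[(a)]
\item $\Sigma'^\vee/\Sigma'\cong\Z/\delta\oplus\Z[\zeta]/N$ as a $G$-module, with $\delta$ even;
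\item $\Z/\delta$ has a generator of square $-p/\delta$ modulo $2\Z$;
\item $-\delta N$ is not a square modulo $p$.
\end{enumerate}
Then $\Sigma$, with its $G$-action, belongs to a surface $S$ of index $p$ as in Theorem \ref{thm}.
\end{Criterion}

\begin{proof}
\emph{The lattice.} Since $p\leq19$, the field $\Q(\zeta)$ has class number one. Hence its real subfield has units of all signatures. Choose a real unit $u$ which is positive at exactly one real place. Its norm $(-1)^{(p-3)/2}$ is the Legendre symbol of $u$ modulo $1-\zeta$. By (c), we may multiply $u$ by the square of a real cyclotomic unit to achieve $Nu\equiv\delta$ mod $1-\zeta$. Thus there is $\beta=\bar\beta\in\Z[G]$ with $\beta(1)=\delta$ and $\beta(\zeta)=Nu$.

Let $M=\Z[G]$, where $x.y$ is the coefficient of $1$ in $\beta x\bar y$. This lattice is even, because $\delta$ is, and it has signature $(3,p-3)$. Its discriminant group is $\Z[G]/\beta=\Z/\delta\oplus\Z[\zeta]/N$. With $h=\sum g^j$, the first summand is generated by $h/\delta$, of square $p/\delta$.

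Invariant non-degenerate forms on the second summand correspond to hermitian forms of rank one. Any two are isometric, since $\Q(\zeta)$ is unramified at the primes dividing $N$. An invariant quadratic refinement is unique, because $1-\zeta$ acts invertibly. Hence $\Sigma'$ and $M$ glue equivariantly to an even unimodular lattice $\Lambda$. By \eqref{eq:euler} it has signature $(3,19)$.

\emph{The K3 surface.} Let $T\subset M$ be the part on which $g$ acts through faithful characters. Let $X$ be a marked K3 surface whose period is a positive eigenvector in $T\otimes\C$. Then $\Pic(X)=T^\perp$, and the roots in $\Pic(X)$ orthogonal to $h$ are those of $\Sigma$. Add an invariant strictly dominant vector of $\Sigma$ to a large multiple of $h$. This class is orthogonal to no root, so it is ample for a suitable marking. By the Torelli theorem, $g$ is induced by an automorphism. The class $h$ defines an equivariant contraction $X\to\bX$ of the curves spanning $\Sigma$.

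\emph{The fixed curves.} We must show that every fixed curve $\Gamma$ is contracted. The first Betti number of the fixed locus counts the cyclotomic summands of the $G$-module $\Lambda$ \cite{Edmonds}. It vanishes, because $\Lambda\otimes\Z_p$ is a permutation module. Hence $\Gamma$ is a $(-2)$-curve. If it is not contracted, its image in $\bX$ is ample, so $\Gamma$ and $\Sigma$ span an indefinite lattice.

On the other hand, $\Gamma$ misses the copies of $R$. It can meet $\Sigma_i$ only transversally, at the outer fixed point of a tip. Along a chain of invariant curves starting from a fixed curve, the successive fixed points have eigenvalues $(\zeta^{j+1},\zeta^{-j})$. Hence a chain of $n-1$ curves joins two fixed curves only if $p\mid n$. The central curve of a fork is fixed, and its arms have determinants prime to $p$. Thus $\Gamma$ misses the forks. Likewise it meets each chain $\Sigma_i$ at most once, at an end. So $\Gamma$ and $\Sigma$ form a Dynkin diagram, a contradiction.

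Therefore $G$ acts freely in codimension one on $\bX$, and $S=\bX/G$ is as required.
\end{proof}

\subsection{Application}
The criterion applies to every entry of Table \ref{T:types} with a subscript, the subscript being $\delta$. These entries are determined among the candidates by $\Sigma$ and its $G$-action, so $S$ has the desired type.

With two exceptions, we take $N=\det R$ and let $C=\Sigma'/\Sigma$ consist of invariant classes. Its order is then given by
\[
|C|^2\,\delta=\det\Sigma_1\det\Sigma_2\det R.
\]
Thus (c) concerns $-\det\Sigma_1\det\Sigma_2$, and it holds for every series of odd prime index in Table \ref{T:series}. If $C\neq0$, we generate it by a class of minimal norm 4 and of order $|C|\in\{2,3,4\}$. The only non-cyclic case is $(D_{10},D_6;A_1)$. There we use $(s,0,a)$ and $(s',s,0)$, where $s,s'$ are the spinor classes and $a$ is the non-zero class of $A_1$. Conditions (a) and (b) are read off from \eqref{eq:norms}, one prime at a time.

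\begin{Example}
Take $(D_7,A_9;A_1)$ with $p=3$. The class of order two in $A_9$ and the class $a$ have norms $\frac52+\frac32=4$. Adjoining their sum leaves $\Z/4\oplus\Z/5$, with generators of squares $-\frac74$ and $-\frac{12}5$. A generator $x$ of square $-\frac3{20}$ has $(5x)^2=-\frac{15}4\equiv-\frac74$ and $(4x)^2=-\frac{12}5$, as required.
\end{Example}

In both exceptions we have $\delta=N=2$, and $C$ is a simplex code on 15 curves.
\begin{itemize}
\item For $(D_4,A_0;D_4+A_1)$ we have $\Sigma=D_4+3D_4+3A_1$. Take the words $(x;x,x,x;0,0,0)$ and the $G$-orbit of $(0;v,s,s';a,a,0)$, where $v$ is the vector class.
\item For $(A_1,A_0;2A_1)$ we have $\Sigma=A_1+7A_1+7A_1$. Take $(a;a,\dots,a;0)$ and the words $(0;w;w)$, where $w$ runs through a cyclic simplex code of length 7.
\end{itemize}

\subsection{Two variants}
For $(D_{10},A_0;A_2+A_1)$ with $I=3$, glue a spinor class of $D_{10}$ to the three copies of $A_1$. The remaining 2-part has an orthogonal basis of three elements of square $-\frac32$. The 3-part has one of three elements of square $-\frac23$. Both bases are permuted cyclically. Hence $\Sigma'$ glues to $M=\Z[G]$ with $\beta=6$. Again $\Lambda\otimes\Z_3$ is a permutation module, and the above proof applies.

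For $(\bD_4,A_0;A_1)$ with $I=9$, let $g$ act on $\Sigma=D_4+9A_1$ by triality and cyclic permutation. Glue the three non-zero classes of $D_4$ equivariantly to the three $g^3$-invariant sets of six nodes. This leaves $\Z/2\oplus\Z[\zeta_9]/2$, with an invariant class of square $-\frac92$. Take $M=\Z[G]$ with
\[
\beta=(g+g^{-1})(g^3+g^{-3}-1).
\]
Then $\beta(1)=2$, $\beta(\zeta_3)=-1$ and $\beta(\zeta_9)=-2(\zeta_9+\zeta_9^{-1})$. So $M$ is even of signature $(3,6)$ and glues to $\Sigma'$ as before. The $\zeta_3$-part of $M$ is $A_2$ with its form multiplied by 3. It has no roots and odd determinant, so the roots orthogonal to $h$ and $T$ are still those of $\Sigma$.

As above, the fixed curves of $g^3$ are disjoint $(-2)$-curves, and those outside $\Sigma$ miss $\Sigma$. If there were any of the latter, their sum would be a class of negative square in $M^G=\Z h$. Hence this type occurs as well.

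\section{Constructions from log Calabi--Yau pairs}\label{s:pairs}

Let $(Y,\Delta)$ be a klt pair on a smooth rational surface, with $\Delta\geq0$ and $K_Y+\Delta\equiv0$. Take a negative definite configuration of $\rho(Y)-1$ curves containing the support of $\Delta$. Its contraction is crepant, so it yields a $\Q$-homology projective plane with quotient singularities and $K\equiv0$. The type is read off from the dual graph after contracting $(-1)$-curves.

At a node of $\Delta$ whose branches have log discrepancies $\alpha,\alpha'$, the toric divisor with coprime weights $(w,w')$ has log discrepancy $w\alpha+w'\alpha'$. If this equals one, we call the divisor a \emph{cut}. We extract a cut by the minimal sequence of blow-ups, and we never contract it.

\subsection{Four lines}
This construction follows \cite{Kollar,AL}. Let $\Delta=\sum(1-k_i/I)L_i$ for four general lines in $\PP^2$, where $\sum k_i=I$. An arrow $k_i\to k_j$ denotes the cut of weights $((I-k_j)/k_i,1)$ over $L_i\cap L_j$. It meets the strict transform of $L_i$. We use the following sets of four cuts.
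\[
\begin{array}{cll}
I&\text{cuts}&\text{type}\\ \hline
4&1\to1'\to1''\to1'''\to1&(A_9,A_9)\\
7&1\to2\to1'\to1,\ \ 3\to1'&(A_{11},A_4)\\
7&1\leftrightarrow1',\ \ 2\to3\to1&(A_4,A_{11})\\
11&2\leftrightarrow3,\ \ 5\to1\to2&(A_{11},A_0)\\
11&1\leftrightarrow5,\ \ 2\to3\to5&(A_0,A_{11})\\
14&2\leftrightarrow4,\ \ 3\to2,\ \ 5\to4&(A_5,A_1)
\end{array}
\]
In each case the other curves $D_i$ in the total transform form two chains. By adjunction, their log discrepancies $\alpha_i>0$ satisfy $(\sum\alpha_iD_i).D_j\leq0$, with strict inequality at the ends. Hence the chains are negative definite. In rows two to five, one chain has log discrepancies
\[
\tfrac17(5,3,1,4),\qquad\tfrac17(6,5,4,3,2,3,4,5,6),\qquad\tfrac1{11}(9,7,5,8),\qquad\tfrac1{11}(10,9,8,7,6).
\]
Its determinant is $35,35,11,11$, respectively, which identifies the type.

\subsection{Extremal rational elliptic surfaces}
Let $J$ be an extremal rational elliptic surface in the notation of \cite{MP}, with zero section $O$ and a multiplicative fiber $F_0$. We define a surface $Y$ with a $(-1)$-curve $B$ and a divisor $F\equiv-mK_Y$ of Kodaira type.

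For $m=1$, let $Y=J$ and $B=O$, and let $F$ be the additive fiber. For $m>1$, take a torsion section $P$ of order $m$ which meets the identity component of $F_0$. On $X_{4422}$ this is the section meeting both $I_4$ fibers non-trivially. Contract $O$ and blow up $P\cap F_0$, with exceptional curve $B$. Then $P$ becomes a $(-2)$-curve. Together with the non-identity fiber components connected to it, it supports $F$. In both cases $F_0\equiv-K_Y$, and $B$ meets $F$ in a single component, of multiplicity $m$.

For $I=mb$ we take
\[
\Delta=\tfrac1IF+\bigl(1-\tfrac1b\bigr)F_0
\]
and make two cuts. The first lies over a node of $F$, specified in Table \ref{T:ell} by the multiplicities of its branches; there is only one cut over that node. The second lies over a node of $F_0$ on the component meeting $B$. It has weights $(b-1,1)$, or $(b-2,2)$ for the types marked $\dagger$, the first weight belonging to that component.

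We contract $B$, all other curves above $F$ and $F_0$, and the remaining non-identity fiber components of $J$. These are $\rho-1$ curves, because $J$ is extremal.

\begin{table}[ht!]
\small
\[
\begin{array}{|ccccc|l|l|}
\hline
I&m&J&F&F_0&\text{node of }F&\text{type}\\ \hline
4&1&X_{141}&I_1^*&I_4&(2,2)&(A_{17},A_1)\\
&1&X_{141}&I_1^*&I_1&(2,2)&(A_5,A_1;A_3)\\
&1&X_{222}&I_2^*&I_2&(2,2)\text{ nearest to }B&(\bA_5,A_9;A_1)\\
&1&X_{411}&I_4^*&I_1&(2,2)\text{ nearest to }B&(\bA_{13},A_5)\\
&1&X_{431}&IV^*&I_3&(2,3)\text{ nearest to }B&(A_{13},A_5)\\
&1&X_{431}&IV^*&I_1&(2,3),\text{ two choices}&(A_5,A_5;A_2),\ (A_9,A_1;A_2)\\
&2&X_{141}&I_4^*&I_1&(2,2)\text{ on }P,\text{ two choices}&(\bA_{17},A_1),\ (\bA_9,\bA_9)\\
&2&X_{4422}&I_2^*&I_2&(2,2)&(\bA_{13},A_1;A_1)\\
&2&X_{6321}&IV^*&I_1&(2,3)\text{ on }P&(\bA_5,A_5;A_2)\\ \hline
6&1&X_{321}&III^*&I_2&(2,4)&(A_{15},A_0)\\
&1&X_{321}&III^*&I_1&(2,4)&(A_9,A_0;A_1)\\
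&2&X_{8211}&III^*&I_2&(2,4)&(A_3,A_6),\ (A_3,D_6)^\dagger\\
&2&X_{8211}&III^*&I_1&(2,4)&(A_3,A_3;A_1)\\ \hline
8&1&X_{211}&II^*&I_1&(4,6),\text{ resp. }(5,6)&(A_{11},A_1),\ (\bA_5,A_9)\\
&2&X_{411}&II^*&I_1&(4,6),\text{ resp. }(5,6)&(A_3,A_5),\ (\bA_{13},A_1)\\
&4&X_{8211}&II^*&I_1&(4,6)&(A_3,\bA_5)\\ \hline
9&1&X_{211}&II^*&I_1&(3,6)&(A_{11},A_0)\\
&1&X_{211}&II^*&I_1&(4,5)&(\bD_4,A_9),\ (\bD_4,D_9)^\dagger\\
&3&X_{9111}&II^*&I_1&(3,6)&(A_2,A_3)\\ \hline
10&1&X_{211}&II^*&I_1&(4,6)&(A_{11},A_0)\\
&2&X_{411}&II^*&I_1&(4,6)&(A_1,A_5),\ (A_1,D_5)^\dagger\\ \hline
\end{array}
\]
\caption{Composite indices from extremal rational elliptic surfaces}\label{T:ell}
\end{table}

\begin{Example}
Take $I=8$, $m=1$ and the node $(5,6)$. The first cut splits $F$ into a fork and a chain $[4,2,2,2,2]$. The fork has a central $(-3)$-curve and arms $[2],[2],[2,2]$, so it is $\bA_5$ of index 8. The second cut turns $F_0$ into $[10,2,2,2,2,2,2]$. The curve $B$ joins the two chains. Five contractions leave $[3,5,2,2,2,2,2,2]$, which has determinant 80 and ends $\frac58,\frac18$. This is the point $A_9$ of series 8b.
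\end{Example}

\subsection{Four further pairs}
In each of the following cases we take the minimal log resolution and blow up the indicated nodes once more. The result has Picard number 11. The total transform contains ten curves of square at most $-2$, which we contract. In the first two cases $\Gamma$ is a cuspidal plane cubic.

\subsubsection{Type $(A_2,A_0;A_1)$, $I=9$}
Let $\Delta=\frac23\Gamma+\frac49L+\frac59L'$, where $L$ is the flex tangent and $L'$ is the tangent at another smooth point. Blow up the last exceptional curve over the flex where it meets $\Gamma$. Blow up the last one over the other tangency where it meets $L'$. We obtain $[2,2,2,2,2,3,2,2]$, $[3]$ and $[2]$.

\subsubsection{Type $(A_3,A_0;2A_1)$, $I=6$}
Let $\Delta=\frac23\Gamma+\frac13L_1+\frac16L_2+\frac12L_3$. Here $L_i$ is tangent to $\Gamma$ at $p_i$ and meets it again in $p_{i+1}$, for general $p_1$. Blow up the last exceptional curve over $p_3$ where it meets $L_3$. We obtain $[2,2,2,3,2,2,2]$, $[3]$, $[2]$ and $[2]$.

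\subsubsection{Type $(A_3,A_0;A_2)$, $I=6$}
On $\PP^1\times\PP^1$ let
\[
\Delta=\tfrac23\{t=x^3-3x\}+\tfrac12\{t=2\}+\tfrac12\{t=-2\}+\tfrac13\{t=\infty\}.
\]
Over each simple tangency, blow up the last exceptional curve where it meets the first component. We obtain $[2,2,2,3,2,2,2]$, $[3]$ and $[2,2]$.

\subsubsection{Type $(A_1,A_0;A_1)$, $I=10$}
On $\PP^2$ let
\[
\Delta=\tfrac12\{y=x^2\}+\tfrac25\{y=x^2-1\}+\tfrac15\{y=0\}+\tfrac25\{x=1\}+\tfrac35\{y=2ix\}.
\]
Blow up the intersection of the last two lines. We obtain $[2,2,2,2,2,3,2]$, $[3,2]$ and $[2]$.

\subsection{Torus quotients}
Four types of index 4 are left. Let $E=\C/\Z[i]$ and $\eta=(1+i)/2$. The maps
\[
(z,w)\mapsto(iz,-iw),\qquad(z,w)\mapsto(w+\eta,iz)
\]
generate a group of order 16 acting on $E^2$, with irreducible linear part. Its two elements whose linear part is a reflection have no fixed points. Only the 2-torsion points have non-trivial stabilizers. They form orbits of sizes $2,2,4,8$, and the quotient has type $(A_1,A_1;A_3+A_1)$.

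On the resolution, $\{z=0\}$ gives a $(-2)$-curve away from the non-Gorenstein points. It meets $A_1$ and both ends of $A_3$. We thus have a square of $(-2)$-curves with one further curve attached. Omitting other vertices of the square gives $(A_1,A_1;A_4)$ and $(A_1,A_1;D_4)$.

Finally, let $\zeta=\zeta_{12}$, and embed $\Z[\zeta]$ in $\C^2$ by the identity and $\sigma:\zeta\mapsto\zeta^5$. The maps $z\mapsto\zeta^4z$ and $z\mapsto(1-\zeta)\sigma(z)$ generate a non-abelian group $\Z/3\rtimes\Z/8$ acting on the torus, with determinant of order four. No non-trivial element has eigenvalue one. The origin is the only common fixed point and gives $\bA_5$. The other eight fixed points of $\zeta^4$ give one $A_2$. The second non-Gorenstein point has local group of order less than 24, so Table \ref{T:series} leaves only $(\bA_5,A_1;A_2+A_1)$.

This completes the proof of Theorem \ref{thm:big}. \qed

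\section{Index two}\label{s:two}

Let $I=2$. By Section \ref{s:ends}, the non-Gorenstein point is $\sK_n=\frac1{4n}(1,2n-1)$, the quotient of $xy=z^{2n}$ by $-1$. The deformation $xy=(z^2-\varepsilon)^n$ turns it into $A_{n-1}$. Since $H^2(S,T_S)=0$, this extends to a $\Q$-Gorenstein deformation of $S$ preserving the other singularities. (For $n=10$ compare \cite{Urzua}.) Hence $A_{n-1}+R$ is one of the 31 types of \cite{HKO}. As $S$ has at most four singular points, this leaves 73 pairs $(n,R)$, namely the 55 in Table \ref{T:two} and the 18 in \ref{ss:no}.

\begin{Theorem}\label{thm:two}
The types $\sK_n+R$ of index two are exactly those in Table \ref{T:two}.
\end{Theorem}

\begin{table}[ht!]
\small
\begin{tabular}{|c|p{13.6cm}|}
\hline
$n$&$R$\\ \hline
1&$A_9$, $A_8+A_1$, $A_7+A_2$, $A_7+2A_1$, $A_6+A_2+A_1$, $A_5+A_4$, $A_5+A_3+A_1$, $A_5+2A_2$, $3A_3$, $D_9$, $D_8+A_1$, $D_6+A_3$, $D_5+A_4$, $E_8+A_1$, $E_7+A_2$, $E_6+A_3$, $E_6+A_2+A_1$\\
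2&$A_8^*$, $(A_7+A_1)^*$, $A_6+A_2$, $A_5+A_3$, $(2A_4)^*$, $A_4+A_3+A_1$, $D_8^*$, $D_7+A_1$, $D_6+A_2$, $D_6+2A_1$, $D_4+A_3+A_1$, $E_8^*$, $E_7+A_1$\\
3&$A_7^*$, $A_6+A_1$, $(A_5+A_2)^*$, $A_3+2A_2$, $E_7^*$, $E_6+A_1$\\
4&$(A_5+A_1)^*$, $A_4+2A_1$, $(2A_3)^*$, $A_3+A_2+A_1$, $D_6^*$, $D_5+A_1$, $E_6^*$\\
5&$A_5^*$, $A_4+A_1$, $D_5^*$\\
6&$A_4^*$, $(A_3+A_1)^*$, $(2A_2)^*$, $A_2+2A_1$\\
7&$(A_2+A_1)^*$\\
8&$A_2^*$, $(2A_1)^*$\\
9&$A_1^*$\\
10&$0^*$\\ \hline
\end{tabular}
\medskip
\caption{The 55 types of index two (stars refer to \ref{ss:base})}\label{T:two}
\end{table}

\subsection{Obstructions}\label{ss:no}
Now $\Sigma=A_{2n-1}+2R$, and $M$ is positive definite of rank three. Its anti-invariant part $T$ has rank two. By \eqref{eq:h}, $\det T$ equals $\det R$ up to squares.

\subsubsection{}
The type $\sK_2+2A_3+A_2$ has orbifold Euler number $-\frac1{24}$, whereas this number is non-negative by \cite{KM}.

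\subsubsection{}
Ten types are excluded by \ref{ss:code}. For $n=1$ and
\[
R=D_5+D_4,\quad D_7+2A_1,\quad D_6+A_2+A_1,\quad D_5+A_3+A_1,\quad E_7+2A_1,
\]
we have $k\geq2$, but fewer than 12 admissible curves. For
\[
\sK_3+D_6+A_1,\quad\sK_3+A_5+2A_1,\quad\sK_3+2A_3+A_1,\quad\sK_5+A_3+2A_1,
\]
we have $k\geq2$ and 13 admissible curves. Exactly one of them lies outside the support of the code. It is $g$-invariant, so it belongs to $A_{2n-1}$, which is impossible for $n>1$. For $\sK_4+D_4+2A_1$ we have $k\geq3$ and 14 admissible curves. The four in $A_7$ do not fit into a block of size two.

\subsubsection{}
Consider $\sK_1+2A_4+A_1$ with $\ell=5$, and $\sK_2+E_6+A_2$, $\sK_2+A_5+A_2+A_1$, $\sK_4+3A_2$ with $\ell=3$. The $\ell$-part of $R^\vee/R$ is not cyclic, so $C$ contains an invariant class $(x,x)$ of order $\ell$.

It also contains an anti-invariant class $(y,-y)$ of order $\ell$. For $3A_2$ this follows from $\rk T=2$. In the other cases the $\ell$-part of $R^\vee/R$ is a hyperbolic plane over $\mathbb F_\ell$. That of $T^\vee/T$ is not, since $-\det R$ is not a square in $\Q_\ell$. By \eqref{eq:norms}, a combination of the two classes contains a root, a contradiction.

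\subsubsection{}
For $\sK_2+D_5+A_3$ there are ten admissible curves and $\lambda=5$. Hence there is exactly one word, and by invariance it is supported on $2R$. If $|C|=2$, the discriminant group of $\Sigma'$ still has length five. So $C$ is generated by a class $(x,x')$ of order four on $2R$, where $x$ and $x'$ have minimal norm two.

The discriminant group of $\Sigma'$ is then $(\Z/4)^3$, so $M=\langle4\rangle^3$. It contains the isotropic element $(x,0)$ of order four. But a sum of three squares which are not all even is not divisible by 8.

\subsubsection{}
For $\sK_2+2D_4$ we find $C\cong(\Z/2)^3$. Thus $M$ has determinant 16 and a discriminant group of length three, which forces $M=\langle2\rangle^2+\langle4\rangle$. However, no vector of $\Sigma^\vee$ has square $\frac12$ modulo $\Z$.

\subsubsection{}
For $\sK_1+2D_4+A_1$ we work on $V$. The primitive closure of the exceptional lattice contains $K_V$ and has cyclic discriminant group. This group must be generated by the class of the curve $a$ spanning $A_1$. Hence $(h_S+a)/2\in\Pic(V)$ for a generator $h_S$ of the orthogonal complement. Pulling back to $X$, we see that the two curves above $a$ lie in the same words. But $k=4$, so the 15 admissible curves form blocks of size one.

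\subsection{Existence by base change}\label{ss:base}
Let $J:y^2=f(x,t)$ be an extremal rational elliptic surface. Let $X$ be the K3 surface obtained by the quadratic base change branched at two semistable fibers $t_0,t_1$, and let $\jmath$ be the deck transformation. Above a fiber $I_n$ lies a fiber $I_{2n}$. The involution $\jmath$ preserves its components and fixes the even-numbered ones pointwise.

Suppose first that the two fibers are $I_a$ and $I_b$ with $a,b>0$. In each fiber above them, omit one neighbour of the identity component. The other components and $O$ form a chain $A_{2a+2b-1}$ containing the fixed locus of $\jmath$. We obtain $\sK_{a+b}+R$, where $R$ comes from the other fibers of $J$. The list in \cite{MP} yields the 22 starred types.

For the rest we use involutions of base change type \cite{Kondo,HS}, specializing the families of \cite{S} so that they acquire fixed curves. Let $\xi(t)$ be a polynomial of degree at most two. Assume that $f(\xi(t),t)$, viewed as a sextic form, is zero or has odd order exactly at $t_0$ and $t_1$. Then $x=\xi$ defines a $\jmath$-anti-invariant section $P$ of $X$ disjoint from $O$. Let $g$ be $\jmath$ followed by translation by $P$. We require the following.
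\begin{itemize}
\item At $t_0$ the fiber is $I_n$, and $\xi(t_0)$ is the simple root of $f(x,t_0)$.
\item At $t_1$ the fiber is smooth, or $P$ is a two-torsion section meeting a non-identity component.
\end{itemize}
Then $g$ has no fixed points above $t_1$. Above $t_0$ it acts on the identity component as multiplication by $-1\in\mathbb G_m$. So its fixed locus lies in the chain $A_{2n-1}$ of the other components. Contracting this chain and dividing by $g$ gives a surface with $K\equiv0$, a single singular point $\sK_n$, and Picard number $11-n$.

The sections $O$ and $P$ map to one $(-2)$-curve $B$. It meets each unramified fiber where $O$ and $P$ do. It remains to choose $R$ among $B$ and the components of the fibers other than $t_0$. Table \ref{T:base} lists the data. We use the Weierstrass forms from \cite{S}:
\[
\begin{array}{ll@{\qquad}ll}
X_{8211}:&x(x^2+(t^2+2)x+1)&X_{3333}:&x^3+(3tx+t^3-1)^2/4\\
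X_{6321}:&x(x^2+(t^2/4+t-2)x+1-t)&X_{222}:&x(x-1)(x-t)\\
X_{5511}:&x^3-tx^2+((1-t)x-t)^2/4&X_{141}:&x(x^2+t(t+2)x+t^2)\\
X_{4422}:&x(x-1)(x-t^2)
\end{array}
\]

\begin{table}[ht!]
\small
\renewcommand{\arraystretch}{1.15}
\[
\begin{array}{|cccc|cl|}
\hline
J&\xi&t_0&t_1&n&R\\ \hline
X_{8211}&0&2i&\infty&1&A_7+2A_1,\ A_8+A_1,\ D_8+A_1,\ E_8+A_1\\
&-1-it/2&2i&5i/2&1&A_9\\ \hline
X_{6321}&0&-8&\infty&1&A_5+2A_2,\ A_7+A_2,\ E_7+A_2\\
&0&-8&1&1&E_6+A_2+A_1\\
&0&0&1&3&E_6+A_1\\
&(1-t)(t+8)/8&-8&-9&1&A_5+A_4\\
&16(t+8)/3&-8&-25/3&1&A_6+A_2+A_1\\
&3-9t/4&1&4/3&2&A_6+A_2\\
&\frac{-13+7\sqrt{-7}}{16}\,t&0&-\frac{1+\sqrt{-7}}4&3&A_6+A_1\\
&-(t+11)^2/4&\infty&-25/2&6&A_2+2A_1\\ \hline
X_{5511}&-\frac{3+\sqrt5}8&\frac{11+5\sqrt5}2&-\frac{3+\sqrt5}{10}&1&D_5+A_4\\
&-(243t^2+27t+1)/4&0&-1/18&5&A_4+A_1\\ \hline
X_{4422}&0&1&0&2&D_7+A_1,\ D_4+A_3+A_1\\
&(t+1)/2&-1&-1/2&2&A_5+A_3\\
&4t-4&1&5/4&2&A_4+A_3+A_1\\
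&1&0&1&4&D_5+A_1\\
&2it+1&0&i/2&4&A_4+2A_1\\
&(2t-1)^2&0&1/3&4&A_3+A_2+A_1\\ \hline
X_{3333}&(1-t)(t+19)/4&\infty&11/2&3&A_3+2A_2\\ \hline
X_{222}&0&1&0&2&E_7+A_1,\ D_6+2A_1\\
&4t(1-t)&1&3/4&2&D_6+A_2\\ \hline
X_{141}&0&-4&\infty&1&3A_3,\ D_6+A_3,\ D_9\\
&-t(t+4)/4&-4&-16/3&1&E_6+A_3,\ A_5+A_3+A_1\\ \hline
\end{array}
\]
\caption{The 33 unstarred types of index two}\label{T:base}
\end{table}

\begin{Example}
In the first row, $B$ meets a single component $\Theta_0$ of the octagon at $\infty$, and it misses one component of the $I_2$ fiber. Omitting $\Theta_0,\Theta_1,\Theta_2$ or $\Theta_3$ from the octagon gives the four lattices listed.

For $X_{4422}$ and $\xi=(2t-1)^2$ we have $f(\xi,t)=4t(3t-1)(t-1)^2(2t-1)^2$. The section meets a non-identity component only at $t=1$. So $B$ and one component of that fiber span $A_2$, while the fibers at $\infty$ and $-1$ contribute $A_3$ and $A_1$.
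\end{Example}

This proves Theorem \ref{thm:two}. \qed

\subsection{Conclusion}
Part (i) of Theorem \ref{thm} and the rigidity in (iii) are contained in Proposition \ref{prop:two}. Part (ii) follows from Theorems \ref{thm:big} and \ref{thm:two}. Since there are finitely many types, $h^2$ is bounded. Hence the polarized surfaces $(\bX,h)$ with their $G$-actions form a bounded family, and so do the surfaces $S$. Stratify this family so that it is locally trivial on each stratum. By rigidity, it contains only finitely many isomorphism classes. In particular each $S$ has finitely many conjugates under $\mathrm{Aut}(\C)$, and so it is defined over a number field. \qed

\end{document}
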